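# Daubechies wavelets for every dilation matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every expansive integer matrix $A$, in every dimension, and for every $s$, we construct an orthonormal wavelet basis of $L^2(\mathbb R^d)$ with $|\det A|-1$ real, compactly supported generators of class $C^s$. The supports have diameter $O(s)$, which is the optimal order for the scaling function. Even the case $s=1$, $A=\begin{pmatrix}1&-1\\1&1\end{pmatrix}$ has been open since the work of Cohen and Daubechies in 1993. We also answer both parts of a question of Han and Lu on tight balanced multiframelets.

## 1. Introduction

A *dilation matrix* is a $d\times d$ integer matrix $A$ whose eigenvalues all have modulus greater than one. Put $q=|\det A|\ge2$ and $B=A^{T}$. The system *generated* by finitely many functions $\psi_j$ is
$$\{q^{n/2}\psi_j(A^n\cdot-k):\ n\in\mathbb Z,\ k\in\mathbb Z^d\}.$$

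**Theorem 1.** *For every dilation matrix $A$ there is a constant $C_A$ with the following property. For every integer $s\ge1$ there are real-valued functions $\phi,\psi_1,\dots,\psi_{q-1}\in C^s(\mathbb R^d)$, supported in $[-C_As,C_As]^d$, such that:*

1. *the integer shifts of $\phi$ are orthonormal, and $\int\phi=1$;*
2. *$\phi$ and the $\psi_j$ are finite linear combinations of the functions $\phi(A\cdot-k)$, $k\in\mathbb Z^d$;*
3. *$\psi_1,\dots,\psi_{q-1}$ generate an orthonormal basis of $L^2(\mathbb R^d)$;*
4. *each $\psi_j$ has at least $s$ vanishing moments.*

The linear growth of the support of $\phi$ cannot be improved for any $A$ (Proposition 9).

### Previous results

Daubechies [8] proved Theorem 1 for $d=1$, $A=2$, and tensor products give $A=2I$. Arbitrarily smooth nonseparable examples were known for special matrices. Ayache [1] treated $2I_2$, and Belogay and Wang [3] treated planar matrices with $A^2=\pm2I$, such as $\begin{pmatrix}1&1\\1&-1\end{pmatrix}$.

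For a general dilation matrix, the best results give up either compact support or orthonormality.

* **Without compact support.** Bownik [4] constructed orthonormal wavelets of any finite regularity with rapid decay. Han [10] obtained exponential decay. More recently, Bownik [5] obtained band-limited Schwartz wavelets.
* **Without orthonormality.** Gröchenig and Ron [9] constructed smooth compactly supported tight frames. Han [10] did so with arbitrarily many vanishing moments.

The standard test case is the quincunx matrix $\begin{pmatrix}1&-1\\1&1\end{pmatrix}$, studied by Cohen and Daubechies [6]. Han, Jiang, Shen and Zhuang [12, §1] record that it is unknown whether this matrix admits even one $C^1$ compactly supported orthonormal refinable function. I know of no later solution. Theorem 1 settles the problem for all matrices and all orders of smoothness.

### The question of Han and Lu

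Han and Lu [13] start from any compactly supported refinable vector function with $r\ge2$ components. They derive a *quasi-tight* framelet, whose Parseval identity carries signs $\pm1$. It has the maximal number of vanishing moments, is balanced to the same order, and has a transform that uses only finite filters. In [13, §5] they ask whether the signs can be removed, for every refinable vector or at least for special ones.

To state the answer, write $e(t)=e^{-2\pi it}$, $\hat f(\xi)=\int f(x)e(x\cdot\xi)\,dx$ and $\mathbb T=\mathbb R/\mathbb Z$. Consider the relations
$$\hat\Phi(B\xi)=a(\xi)\hat\Phi(\xi),\qquad \hat\Psi(B\xi)=b(\xi)\hat\Phi(\xi),\tag{1}$$
where $a,b$ are matrices of trigonometric polynomials. The pair $(a,b)$ is a *tight filter bank* if, for every $x\in\mathbb T^d$, the matrix
$$\begin{pmatrix}a(y_1)&\cdots&a(y_q)\\ b(y_1)&\cdots&b(y_q)\end{pmatrix},\qquad \{y_1,\dots,y_q\}=\{y\in\mathbb T^d:By=x\},\tag{2}$$
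has orthonormal columns.

Han and Lu may first replace $\hat\Phi$ by $\theta\hat\Phi$, and hence $a$ by $a^\theta(\xi)=\theta(B\xi)a(\xi)\theta(\xi)^{-1}$. Here $\theta$ is *strongly invertible*: both $\theta$ and $\theta^{-1}$ are trigonometric polynomial matrices.

Let $\mathsf N$ be an integer matrix with $|\det\mathsf N|=r$. Let $\kappa_1,\dots,\kappa_r$ represent $\mathbb Z^d/\mathsf N\mathbb Z^d$, and let $\Upsilon(\xi)$ be the column $(e(\mathsf N^{-1}\kappa_j\cdot\xi))_{j=1}^r$. By [13, Theorem 2.5], $(a,b)$ is *$\mathsf N$-balanced of order $n$* exactly when
$$b(\xi)\Upsilon(\xi)=O(|\xi|^n),\qquad a(\xi)\Upsilon(\xi)=c(\xi)\Upsilon(B\xi)+O(|\xi|^n)\qquad(\xi\to0)\tag{3}$$
for a scalar trigonometric polynomial $c$ with $c(0)\ne0$.

**Theorem 2.**

**(a)** *In every dimension there is a compactly supported $2I$-refinable vector $\Phi\in(L^2)^2$ with stable shifts and mask $a$, such that $a^\theta$ belongs to no tight filter bank for any strongly invertible $\theta$.*

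**(b)** *Let $A$ be any dilation matrix, let $|\det \mathsf N|=r\ge2$, and let $s\ge1$. There are real $C^s$ vectors $\Phi$ and $\Psi$, with $r$ and $r(q-1)$ components and supports of diameter $O(s)$, that satisfy (1) with a tight filter bank. The shifts of $\Phi$ are orthonormal, and $\Psi$ generates an orthonormal basis. If $n$ is the exact number of vanishing moments of $\Psi$, then $n\ge s$ and the filter bank is $\mathsf N$-balanced of order $n$.*

So the signs cannot always be removed. For suitable refinable vectors, however, one can remove both the signs and the redundancy, for every dilation and every multiplicity.

### Method

Daubechies' construction uses spectral factorization, which fails in several variables. We instead build the whole unitary filter matrix as a product of one-variable factors. There are two steps.

1. Outside thin slabs around the walls of a rectangular grid, an ideal filter bank can be approximated to exponential accuracy by such a product (§§2 and 4). Inside the slabs we know only that the product is unitary.
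2. If the walls lie at *irrational* positions, no backward orbit of $B$ meets them infinitely often. This yields a Lyapunov function showing that the behaviour inside the slabs does not matter (§§3 and 5).

Cascades of one-variable factors are a familiar design tool [14]. The localization in Lemma 5 is in the spirit of Barrington's commutator trick [2]. Nearly ideal filters underlie the constructions in [4, 5], and the transfer-operator test for orthonormality goes back to Lawton [15]. The constant $C_A$ comes from a compactness argument, and we do not estimate it.

### Conventions and standard facts

A *filter* is a trigonometric polynomial $\sum_k c_ke(k\cdot x)$ with **real** scalar or matrix coefficients. Its degree is the largest $|k|_\infty$ that occurs. A square filter is *paraunitary* if it is unitary at every point. For $x\in\mathbb T^d$ put
$$\langle x\rangle=\max_j\operatorname{dist}(x_j,\mathbb Z)\le\tfrac12 .$$
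We use three standard facts.

**(F1) Fejér–Riesz lemma** (see [8]). A nonnegative cosine polynomial in one variable equals $|f|^2$ for a filter $f$ of no larger degree.

**(F2) Unitary extension principle** ([16]; in vector form, [13, Theorem 2.1]). Suppose $\Phi\in (L^2)^r$ is compactly supported, $\hat\Phi(0)$ is a unit vector, $\hat\Psi(0)=0$, and (1) holds with a tight filter bank. Then $\Psi$ generates a Parseval frame. If its components have norm one, this frame is an orthonormal basis.

**(F3) Gramians.** For a compactly supported $L^2$ vector $F$, the Gramian $\operatorname{Gr}_F(x)=\sum_k\hat F(x+k)\hat F(x+k)^*$ is a trigonometric polynomial. It equals $I$ exactly when the shifts of $F$ are orthonormal. If $\hat H(B\xi)=c(\xi)\hat F(\xi)$ for a filter $c$, then
$$\operatorname{Gr}_H(x)=\sum_{By=x}c(y)\operatorname{Gr}_F(y)c(y)^*.$$

## 2. Paraunitary approximation on a grid

Let $X\subset\mathbb T$ be a finite union of disjoint, nondegenerate closed arcs. Assume that $X=-X$ and that $0$ and $\frac12$ are the centres of two of the arcs. The other arcs then come in pairs $I\neq-I$. Put $K=X^d$, and call its connected components *cells*.

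For $n\ge2$, let $\mathcal G_n$ be the set of maps $F:K\to U(n)$ with the following property. There is a constant $C$ such that, for every $L\ge1$, some paraunitary filter $U_L$ of degree at most $CL$ satisfies
$$\|U_L(x)-F(x)\|\le C\langle x\rangle^L\qquad(x\in K).\tag{4}$$
This estimate gives both exponential accuracy on $K$ and contact of order $L$ at the origin. Since $\langle x\rangle\le\frac12$, increasing $L$ by a fixed amount removes the factor $C$ from (4).

The set $\mathcal G_n$ is a group under pointwise multiplication, and it contains every paraunitary filter. Placing an element of $\mathcal G_2$ in any two coordinates gives an element of $\mathcal G_n$.

A *root* is a continuous function $h:X\to\mathbb C$ such that
$$h(-t)=\overline{h(t)},\qquad h(t)^\nu=e(kt)$$
for some integers $\nu\ge1$ and $k$. Different arcs may carry different branches. A *phase* is a function $\prod_jh_j(x_j)$ on $K$, where the $h_j$ are roots. Roots and phases form groups under multiplication.

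**Lemma 3.** *If $h$ is a root, then $\operatorname{diag}\big(h(x_j),\overline{h(x_j)}\big)\in\mathcal G_2$ for each $j$.*

*Proof.* Since $\langle x_j\rangle\le\langle x\rangle$, we may work in one variable $t$. Enlarge the arcs slightly and symmetrically, keeping them disjoint, to obtain $X'$ with $X\subset\operatorname{int}X'$. Extend $h$ to a root on $X'$, and then to a smooth function on $\mathbb T$ with $h(-t)=\overline{h(t)}$.

*Step 1: approximation on $X'$.* Let $p$ be a Fourier partial sum of $h$, corrected by a real constant so that $p(0)=h(0)$. By $C^1$ convergence we can arrange $|p-h|\le\epsilon\langle t\rangle$, with $\epsilon$ as small as we wish.

The filter $\delta=1-p^\nu e(-kt)$ equals $1-(p/h)^\nu$ on $X'$. Fix $\epsilon$ so small that on $X'$ we have $|p|\le2$ and $|\delta|\le\langle t\rangle$, and $p/h$ is the principal $\nu$-th root of $1-\delta$. Then on $X'$,
$$h=p(1-\delta)^{-1/\nu}=p\sum_{i\ge0}c_i\delta^i,\qquad 0\le c_i\le1 .$$
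The filter $P=p\sum_{i\le2L+1}c_i\delta^i$ has degree $O(L)$. For an integer $J\ge1$ independent of $L$, it satisfies
$$|P-h|\le4\langle t\rangle^{2L+2}\le\langle t\rangle^{2L}\ \text{ on }X',\qquad |P|\le2^{JL}\ \text{ on }\mathbb T.$$

*Step 2: a cutoff.* Take a smooth even function with values in $[0,0.95]$ that is $0$ on $X$ and $0.95$ off $X'$. Approximate it in $C^1$ by a cosine polynomial vanishing at $0$, and square the result. This gives a fixed cosine polynomial $u$ with
$$0\le u\le1,\qquad u\le\tfrac14\langle t\rangle\ \text{ on }X,\qquad u\ge\tfrac78\ \text{ off }X'.$$
With $N=JL$, put
$$w=\sum_{i=0}^{N}\binom{2N}{i}u^i(1-u)^{2N-i}.$$
Then $0\le w\le1$. On $X$ we have $1-w\le(4u)^N\le\langle t\rangle^L$. Off $X'$ we have $w\le(4(1-u))^N\le2^{-JL}$.

*Step 3: a contraction.* The filter $\tau=\frac14\sin^2\pi t$ satisfies $\langle t\rangle^2\le\tau\le\langle t\rangle$. Put
$$f_1=Pw(1-\tau^L).$$
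On $X'$ we have $|f_1|\le(1+\tau^L)(1-\tau^L)\le1$. Off $X'$ we have $|f_1|\le2^{JL}2^{-JL}=1$. On $X$,
$$|f_1-h|\le|P-h|+(1-w)+\tau^L\le3\langle t\rangle^L .$$

*Step 4: completion.* By (F1), $1-|f_1|^2=|f_2|^2$ for a filter $f_2$ of degree $O(L)$. On $X$ we have $|f_2|^2\le2|f_1-h|\le6\langle t\rangle^L$. Therefore the paraunitary filter
$$\begin{pmatrix}f_1&-\overline{f_2}\\ f_2&\overline{f_1}\end{pmatrix}$$
is within $6\langle t\rangle^{L/2}$ of $\operatorname{diag}(h,\bar h)$ on $X$. Replacing $L$ by $2L$ finishes the proof. ∎

**Lemma 4.** *Let $\Delta$ be an $n\times n$ diagonal matrix whose diagonal entries are phases. Then $\zeta\Delta\in\mathcal G_n$ for some phase $\zeta$. In particular, conjugation by $\Delta$ preserves $\mathcal G_n$.*

*Proof.* It suffices to treat $\Delta=\operatorname{diag}(g(x_j),1,\dots,1)$, where $g$ is a root. Both $g(0)$ and $g(\frac12)$ are $\pm1$. Multiplying the first entry by $\pm1$ or $\pm e(x_j)$ is multiplication by a paraunitary filter. So we may assume $g(0)=g(\frac12)=1$.

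Then $g=h^n$ for a root $h$. Indeed, on the two symmetric arcs take the continuous $n$-th root of $g$ that equals $1$ at the centre. For each remaining pair $\pm I$, take any continuous $n$-th root on $I$ and extend it by $h(-t)=\overline{h(t)}$.

Now $\bar h\Delta=\operatorname{diag}(h^{n-1},\bar h,\dots,\bar h)$ is a product of $n-1$ blocks from Lemma 3. ∎

**Lemma 5.** *Let $G:K\to SU(n)$ be constant on each cell and satisfy $G(-x)=\overline{G(x)}$. Then $G\in\mathcal G_n$.*

*Proof.* For $z\in\mathbb C$ put $E(z)=\exp\begin{pmatrix}0&-\bar z\\ z&0\end{pmatrix}$. If $|g|=1$, then
$$\operatorname{diag}(1,g)\,E(z)\operatorname{diag}(1,g)^{-1}=E(gz).\tag{5}$$
Call $Y\subset K$ *selectable* if $E(t\mathbf 1_Y)\in\mathcal G_2$ for every real $t$. The set $K$ is selectable, because $E(t)$ is a constant real rotation.

Suppose $Y$ is selectable and a phase $g$ takes only the values $\pm1$ on $Y$. By (5) and Lemma 4,
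$$E(\tfrac t2\mathbf 1_Y)\,E(\tfrac t2g\mathbf 1_Y)=E(t\mathbf 1_{Y\cap\{g=1\}})$$
lies in $\mathcal G_2$. Hence $Y\cap\{g=1\}$ is selectable.

Fix a cell $Q=I_1\times\dots\times I_d$. For each $j$, apply this rule with the root in $x_j$ that equals $1$ on $I_j\cup-I_j$ and $-1$ elsewhere. It follows that $Y=\prod_j(I_j\cup-I_j)$ is selectable.

If $I_j\ne-I_j$, let $g_j$ be the root equal to $i$ on $I_j$, to $-i$ on $-I_j$, and to $1$ elsewhere. For two such indices $j,k$, the phase $g_j(x_j)\overline{g_k(x_k)}$ takes the values $\pm1$ on $Y$. It equals $1$ there exactly when $(x_j,x_k)\in\pm(I_j\times I_k)$. Applying the rule to all such pairs shows that $Q\cup-Q$ is selectable.

If $Q=-Q$, we have thus obtained any element of $SO(2)$ on $Q$, with the identity on all other cells.

If $Q\ne-Q$, conjugate also by some $\operatorname{diag}(1,g_j(x_j))$. This gives the map equal to $E(it)$ on $Q$, to $E(-it)=\overline{E(it)}$ on $-Q$, and to the identity elsewhere. The matrices $E(t)$ and $E(it)$ generate $SU(2)$. So we obtain any element of $SU(2)$ on $Q$, with its conjugate on $-Q$ and the identity elsewhere.

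The copies of $SO(2)$ and $SU(2)$ in the coordinate planes generate $SO(n)$ and $SU(n)$, respectively. On a cell with $Q=-Q$, the value of $G$ lies in $SO(n)$. Multiplying over all pairs $\pm Q$ therefore gives $G$. ∎

## 3. Backward orbits and a Lyapunov function

Fix a norm $|\cdot|$ on $\mathbb R^d$ and numbers $0<\lambda<\mu<1<\Lambda$ such that
$$|B^{-1}\xi|\le\lambda|\xi|,\qquad|B\xi|\le\Lambda|\xi|.$$
For $x\in\mathbb T^d$, let $\rho(x)$ be the least norm of a representative of $x$. Functions on $\mathbb T^d$ are also regarded as periodic functions on $\mathbb R^d$. Choose $r_0>0$ and then $\eta>0$ so that
$$\rho(\xi)=|\xi|\ \text{ for }|\xi|\le2r_0,\qquad 2\eta\le r_0,\qquad\lambda(1+2\eta/r_0)\le\mu.\tag{6}$$

Choose a nonempty finite set $S=-S\subset\mathbb T$ of **irrational** points. Take it so dense that every product of $d$ components of $\mathbb T\setminus S$ lifts to a box of diameter at most $\eta$. The set of *walls* is
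$$\Sigma=\{x\in\mathbb T^d:\ x_j\in S\text{ for some }j\}.$$
A *step* $x\to y$ is a pair of points of $\mathbb T^d$ with $By=x$. A *path* is a sequence of consecutive steps.

**Lemma 6.** *An infinite path $x^{(0)}\to x^{(1)}\to\cdots$ has $x^{(n)}\in\Sigma$ for only finitely many $n$.*

*Proof.* Let $\xi\in\mathbb R^d$ represent $x^{(0)}$. Every representative of $x^{(n)}$ lies in $B^{-n}\xi+\mathbb Q^d$. If the lemma fails, there are an index $j$ and an irrational number $c$ such that
$$(B^{-n}\xi)_j\in c+\mathbb Q\quad\text{for infinitely many }n.$$
On the rational span of $1,c,\xi_1,\dots,\xi_d$, choose a $\mathbb Q$-linear functional $f$ with $f(1)=0$ and $f(c)=1$. Put $\xi'=(f(\xi_1),\dots,f(\xi_d))$. Since $B^{-n}$ has rational entries, $(B^{-n}\xi')_j=1$ for infinitely many $n$. This contradicts $B^{-n}\to0$. ∎

For small $\varepsilon>0$, the set $X=\{t:\operatorname{dist}(t,S)\ge\varepsilon\}$ is as in §2. Put $K=X^d$. Call a step $x\to y$ *forbidden* if
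$$x\in K\quad\text{and}\quad\rho(y)>\mu\rho(x),$$
and *allowed* otherwise. In particular, every step from a point outside $K$ is allowed.

**Lemma 7.** *One can choose $\varepsilon>0$ so that there are a function $V$ on $\mathbb T^d$ and a constant $C$ with*
$$\rho\le V\le C\rho,\qquad V(y)\le\mu V(x)\ \text{ for every allowed step }x\to y .$$

*Proof.* Choose $\delta>0$ so that the closure of $D=\{\rho<\delta\}$ misses $\Sigma$. Then $D\subset K$ for all small $\varepsilon$.

Suppose that for every large $N$ there is a path of $N$ steps, all allowed for $\varepsilon=1/N$, that avoids $D$. A diagonal subsequence converges to an infinite path $(x^{(n)})$ that avoids $D$. If $x^{(n)}\notin\Sigma$, its approximants eventually lie in the corresponding sets $K$, and so $\rho(x^{(n+1)})\le\mu\rho(x^{(n)})$. By Lemma 6 this holds for all large $n$. Hence $\rho(x^{(n)})\to0$, a contradiction.

We may therefore fix a large $N$, and $\varepsilon=1/N$, such that $D\subset K$ and every allowed path of $N$ steps meets $D$. Define
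$$V(x)=\sup\big\{\mu^{-n}\rho(x^{(n)}):\ n\ge0,\ \ x=x^{(0)}\to\dots\to x^{(n)}\text{ an allowed path}\big\}.$$
Clearly $V\ge\rho$, and $V(y)\le\mu V(x)$ for allowed steps.

Once an allowed path enters $D$, it stays there and $\mu^{-n}\rho(x^{(n)})$ is nonincreasing. Thus $V=\rho$ on $D$, and $V\le\mu^{-N}\max\rho$ everywhere. Since $\rho\ge\delta$ off $D$, we get $V\le C\rho$. ∎

From now on $K$ and $V$ are fixed. They depend only on $A$. No continuity of $V$ is needed.

## 4. The filter bank

**Proposition 8.** *For every $L\ge1$ there are scalar filters $m_0,\dots,m_{q-1}$ of degree $O(L)$ such that:*

* *the matrix $(m_j(y))_{0\le j<q,\ By=x}$ is unitary for every $x$;*
* *$m_0(0)=1$, and $m_j(\xi)=O(|\xi|^L)$ as $\xi\to0$ for $j\ge1$;*
* *for every forbidden step $x\to y$,*
$$|m_0(y)|\le\langle x\rangle^L.\tag{7}$$

*Proof.* Let $\gamma_0=0,\gamma_1,\dots,\gamma_{q-1}$ represent $\mathbb Z^d/A\mathbb Z^d$, and define the column
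$$v(y)=q^{-1/2}\big(e(\gamma_j\cdot y)\big)_{j=0}^{q-1}.$$
By orthogonality of characters, $\{v(y):By=x\}$ is an orthonormal basis of $\mathbb C^q$ for each $x$.

*Step 1: an allowed branch over each cell.* Call a continuous lift $x\mapsto\tilde x\in\mathbb R^d$ of a cell $Q$ *good* if $\lambda|\tilde x|\le\mu\rho(x)$ on $Q$. For a good lift, the step $x\to B^{-1}\tilde x$ is allowed.

Every cell has a good lift. Pick $c\in Q$ and a lift with $|\tilde c|=\rho(c)$. Then $|\tilde x|\le\rho(x)+2\eta$ on $Q$. If $\rho(x)\le r_0$, then $|\tilde x|\le2r_0$, and so $|\tilde x|=\rho(x)$. Otherwise $|\tilde x|\le(1+2\eta/r_0)\rho(x)$. In both cases (6) gives the required inequality.

*Step 2: the ideal filter bank.* For $t\in X$, let $\sigma(t)$ be the representative of $t$ in $(-\frac12,\frac12)$, except on the arc centred at $\frac12$, where we take the representative of $t-\frac12$. Then $\sigma$ is continuous and odd, and $2\sigma(t)\equiv2t \pmod 1$. Hence $e(\beta\sigma)$ is a root for every rational $\beta$.

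Apply $\sigma$ coordinatewise on $K$. The diagonal entries of
$$\Delta(x)=\operatorname{diag}\big(e(A^{-1}\gamma_j\cdot\sigma(x))\big)_{j=0}^{q-1}$$
are phases.

A good lift of $Q$ has the form $\tilde x=\sigma(x)+k_Q$ with $k_Q$ constant, and
$$v(B^{-1}\tilde x)=\Delta(x)\,v(B^{-1}k_Q).$$
By symmetry, $\sigma(x)-k_Q$ is then a good lift of $-Q$. We define unit vectors $w_Q$ as follows.

* For each pair of cells $Q\ne-Q$, choose the lifts so that $k_{-Q}=-k_Q$, and put $w_{\pm Q}=v(\pm B^{-1}k_Q)$.
* If $Q=-Q$, both $\sigma(x)+k_Q$ and $\sigma(x)-k_Q$ are good lifts of $Q$. Let $w_Q$ be the normalization of the real vector $v(B^{-1}k_Q)+v(-B^{-1}k_Q)$. This vector is nonzero because $\gamma_0=0$.

In both cases $w_{-Q}=\overline{w_Q}$. Moreover, for $x\in Q$, the vector $\Delta(x)w_Q$ is a linear combination of vectors $v(y)$ with $x\to y$ allowed. Therefore
$$\Delta(x)w_Q\perp v(y)\quad\text{whenever }x\in Q\text{ and }x\to y\text{ is forbidden}.\tag{8}$$

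Choose $G_Q\in SU(q)$ with $G_Qw_Q=(1,0,\dots,0)^T$ and $G_{-Q}=\overline{G_Q}$. This is possible because $SU(q)$ and $SO(q)$ act transitively on the complex and real unit spheres. Let $G=G_Q$ on $Q$. By Lemmas 4 and 5,
$$F=G\,(\zeta\Delta)^{-1}\in\mathcal G_q$$
for some phase $\zeta$. By (8), the first coordinate of $F(x)v(y)$ is zero for every forbidden step.

*Step 3: the polynomial filter bank.* Take a paraunitary $U$ of degree $O(L)$ with $\|U(x)-F(x)\|\le\langle x\rangle^L$ on $K$. Put
$$(m_0(y),\dots,m_{q-1}(y))^T=U(By)\,v(y).$$
Unitarity, the degree bound and (7) follow at once.

Let $\omega$ range over the nonzero points of $\mathbb T^d$ with $B\omega=0$. For $\xi$ near $0$, each step $B\xi\to\xi+\omega$ is forbidden. Unitarity and (7) give
$$\sum_{j\ge1}|m_j(\xi)|^2=1-|m_0(\xi)|^2=\sum_\omega|m_0(\xi+\omega)|^2=O(|\xi|^{2L}).$$
In particular, the real number $m_0(0)$ is $\pm1$. Replace $U$ by $-U$ if necessary. ∎

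## 5. Proof of Theorem 1

Put $\epsilon_0=\min\{\mu,(1-\mu)/(2q)\}$. The function $V$ is bounded and satisfies $V(x)\ge c\langle x\rangle$ for some $c>0$. Since $\langle x\rangle\le\frac12$, there is an integer $L_0\ge1$, depending only on $A$, with
$$\langle x\rangle^{L_0}\sup V\le\epsilon_0V(x)\qquad(x\in\mathbb T^d).\tag{9}$$
Set
$$\alpha=\frac{\log(1/\mu)}{\log\Lambda},\qquad \ell=s+\Big\lceil\frac{s+d+1}{\alpha}\Big\rceil,\qquad L=L_0\ell .$$
Then $s\le L=O(s)$. Take the filters of Proposition 8. They satisfy
$$|m_0(y)|\,V(y)^\ell\le\mu^\ell\,V(By)^\ell\qquad(y\in\mathbb T^d),\tag{10}$$
$$\sum_{By=x}|m_0(y)|^2V(y)\le\frac{1+\mu}2\,V(x)\qquad(x\in\mathbb T^d).\tag{11}$$
For an allowed step, (10) follows from Lemma 7 and $|m_0|\le1$. For a forbidden step, it follows from (7) and (9). In (11), the allowed steps contribute at most $\mu V(x)$, because $\sum_{By=x}|m_0(y)|^2=1$. The forbidden steps contribute at most $q\epsilon_0V(x)$, by (7) and (9).

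Define
$$\hat\phi(\xi)=\prod_{i\ge1}m_0(B^{-i}\xi),\qquad\hat\psi_j(B\xi)=m_j(\xi)\hat\phi(\xi)\quad(1\le j<q).$$
The product converges locally uniformly, with $|\hat\phi|\le1$ and $\hat\phi(0)=1$. Assertion 2 holds by construction.

**Support.** Each partial product is the Fourier transform of a real finite measure supported in
$$\sum_{i\ge1}A^{-i}[-R,R]^d,\qquad R=\max_j\deg m_j=O(s).$$
The partial products converge boundedly, hence as tempered distributions. Since $\sum_i\|A^{-i}\|<\infty$, the distributions $\phi$ and $\psi_j$ are real and supported in $[-C_As,C_As]^d$.

**Smoothness.** Iterating (10) gives
$$|\hat\phi(\xi)|\,V(B^{-n}\xi)^\ell\le\mu^{n\ell}V(\xi)^\ell\qquad(n\ge1).$$
For $|\xi|>r_0$, let $n$ be the least positive integer with $|B^{-n}\xi|\le r_0$. Then $V(B^{-n}\xi)\ge|B^{-n}\xi|>r_0/\Lambda$. Also $|\xi|\le\Lambda^nr_0$, so $\mu^n\le(r_0/|\xi|)^\alpha$. Therefore
$$|\hat\phi(\xi)|\le\Big(\frac{\Lambda V(\xi)}{r_0}\Big)^{\ell}\Big(\frac{r_0}{|\xi|}\Big)^{\alpha\ell}\qquad(|\xi|>r_0).\tag{12}$$
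Since $V$ is bounded and $\alpha\ell\ge s+d+1$, we get $\phi\in C^s$. Hence $\psi_j\in C^s$ as well.

**Orthonormal shifts.** Let $g=\operatorname{Gr}_\phi$. Since $V$ vanishes on $\mathbb Z^d$, (12) shows that $\hat\phi(k)=0$ for all $k\in\mathbb Z^d\setminus\{0\}$. Hence $g(0)=1$. As $g$ is a trigonometric polynomial, $|g-1|\le C\rho\le CV$ for some $C$.

By (F3),
$$g(x)-1=\sum_{By=x}|m_0(y)|^2\,(g(y)-1).$$
Applying (11) repeatedly gives $|g-1|\le C\big(\frac{1+\mu}2\big)^nV$ for every $n$. Thus $g=1$, which proves assertion 1.

**The basis.** By Proposition 8, $\hat\psi_j(\xi)=O(|\xi|^L)$, which proves assertion 4. By (F3), $\operatorname{Gr}_{\psi_j}(x)=\sum_{By=x}|m_j(y)|^2=1$, so $\|\psi_j\|_2=1$. Assertion 3 now follows from (F2). ∎

## 6. Linear growth is necessary

The following is a version of the classical principle that smooth refinable functions satisfy Strang–Fix conditions.

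**Proposition 9.** *Let $\phi\in C^s$ be supported in a translate of $[-R,R]^d$. Suppose that $\hat\phi(0)\ne0$ and $\hat\phi(B\xi)=m(\xi)\hat\phi(\xi)$ for a trigonometric polynomial $m$. Then $R\ge\beta s/2$, where $\beta=\log(1/\lambda)/\log\Lambda>0$.*

*Proof.* Fix $k\in\mathbb Z^d\setminus\{0\}$. The refinement equation and the periodicity of $m$ give
$$\hat\phi(B^n\xi)\,\hat\phi(k+\xi)=\hat\phi(\xi)\,\hat\phi(B^n(k+\xi)).$$
Choose $\delta>0$ so that $|\hat\phi|$ is bounded away from zero on $\{|\xi|\le\delta\}$. For small $\xi\ne0$, take the largest $n$ with $\Lambda^n|\xi|\le\delta$.

We have $|\hat\phi(\xi')|\le C|\xi'|^{-s}$ for all $\xi'\neq0$, and $|B^n(k+\xi)|\ge\lambda^{-n}|k+\xi|$. It follows that
$$|\hat\phi(k+\xi)|\le C'\lambda^{ns}\le C''|\xi|^{\beta s}.$$

So the entire function $z\mapsto\hat\phi(z,0,\dots,0)$ vanishes to order at least $\beta s$ at every nonzero integer, and it does not vanish at $0$. After multiplication by an exponential, it is bounded by $Ce^{2\pi R|\operatorname{Im}z|}$. Jensen's formula on $|z|=T$ gives
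$$(2+o(1))\,\beta sT\le4RT+O(1).$$
Let $T\to\infty$. ∎

## 7. Proof of Theorem 2

### Part (a)

First let $d=1$ and $A=2$. Put $\phi_1=\mathbf 1_{[0,1)}$. On $L^2$ functions supported in $[0,1]$, the map $f\mapsto f(2\cdot)-\frac23f(2\cdot-1)$ has norm $\sqrt{13/18}<1$. So there is a nonzero such function $f$ with
$$f(x)=f(2x)-\tfrac23f(2x-1)+\phi_1(2x)-\phi_1(2x-1).$$
Integration gives $\int f=0$. Hence all the integer shifts of $\phi_1$ and $f$ are mutually orthogonal.

Put $\phi_2=3f-2f(\cdot-1)$, $\Phi=(\phi_1,\phi_2)^T$ and $z=e(\xi)$. Since $|3-2z|\ge1$, the shifts of $\Phi$ are stable, that is, they form a Riesz sequence. In particular, the mask of $\Phi$ is unique. It is
$$a(\xi)=\begin{pmatrix}\frac12(1+z)&0\\[2pt] \frac12(1-z)(3-2z^2)&\frac16(3-2z^2)\end{pmatrix}.$$

If $\theta$ is strongly invertible, then $\det\theta$ is a unit in the ring of Laurent polynomials, hence a monomial. Therefore $|\det a^\theta|=|\det a|$.

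Suppose $a^\theta$ belongs to a tight filter bank. Then the $2\times4$ matrix $\big(a^\theta(\xi),\,a^\theta(\xi+\frac12)\big)$ is a contraction, so its squared Hilbert–Schmidt norm is at most $2$. Every $2\times2$ matrix $M$ satisfies $2|\det M|\le\|M\|_{HS}^2$. Thus
$$|\det a(\xi)|+|\det a(\xi+\tfrac12)|\le1.$$
At $\xi=\frac14$, the left side equals $5\sqrt2/6>1$, a contradiction.

For $d>1$, take the tensor product of $\Phi$ with $\mathbf 1_{[0,1)^{d-1}}$, and apply the same argument at the points $(\pm\frac14,0,\dots,0)$. ∎

### Part (b)

Use the filters $m_j$ of §5. Let $n$ be the least order of vanishing at $0$ among $m_1,\dots,m_{q-1}$. Then $n\ge s$. Also $n=O(s)$, because a nonzero trigonometric polynomial of degree $R$ cannot vanish to order greater than $2dR$.

*Step 1: multiplicity $r$.* We use wavelet packets [7]. If $k=j_1+j_2q+j_3q^2+\cdots$ in base $q$, define
$$\hat p_k(\xi)=\prod_{i\ge1}m_{j_i}(B^{-i}\xi).$$
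Then $p_0=\phi$ and $\hat p_{qk+j}(B\xi)=m_j(\xi)\hat p_k(\xi)$ for $0\le j<q$. All the $p_k$ are real and $C^s$, with supports in a cube of side $O(s)$ about the origin.

By (F3), if the shifts of $p_0,\dots,p_{k-1}$ are orthonormal, so are those of $p_0,\dots,p_{qk-1}$. Hence the shifts of all the $p_k$ together form an orthonormal system. Put
$$W=(p_0,\dots,p_{r-1})^T,\qquad\Psi=(p_r,\dots,p_{qr-1})^T.$$
These satisfy (1) with filters $a_W,b_W$ given by
$$\begin{pmatrix}a_W\\b_W\end{pmatrix}=I_r\otimes(m_0,\dots,m_{q-1})^T.$$
The corresponding matrix (2) is unitary.

For $k\ge1$ we have $\hat p_k(\xi)=O(|\xi|^n)$. If $m_j$ vanishes to order exactly $n$, so does every $\hat p_{jq^i}$, and one of the numbers $jq^i$ lies in $[r,qr)$. So $\Psi$ has exactly $n$ vanishing moments, and
$$\hat W(\xi)=\hat\phi(\xi)\,(1,0,\dots,0)^T+O(|\xi|^n).$$
By (F2), $\Psi$ generates an orthonormal basis.

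*Step 2: balancing.* Apply Lemma 4 to $\operatorname{diag}\big(e(\mathsf N^{-1}\kappa_j\cdot\sigma(x))\big)_{j=1}^r$, noting that $\sigma(\xi)=\xi$ near $0$. Multiply on the right by a constant orthogonal matrix with first column $r^{-1/2}(1,\dots,1)^T$. By (4), we obtain a paraunitary $\theta$ of degree $O(n)$ whose first column is
$$r^{-1/2}\zeta(\xi)\Upsilon(\xi)+O(|\xi|^n)$$
for a phase $\zeta$. Define
$$\hat\Phi=\theta\hat W,\qquad a(\xi)=\theta(B\xi)a_W(\xi)\theta(\xi)^*,\qquad b=b_W\theta^*.$$
Then (1) holds, the matrix (2) is unitary, and $\operatorname{Gr}_\Phi=I$. The vector $\Phi$ is real and $C^s$, with support of diameter $O(s)$.

The function $f=r^{-1/2}\zeta\hat\phi$ is smooth and nonzero near $0$, and $\hat\Phi=f\Upsilon+O(|\xi|^n)$. Substituting this in (1) gives
$$b(\xi)\Upsilon(\xi)=O(|\xi|^n),\qquad a(\xi)\Upsilon(\xi)=\frac{f(B\xi)}{f(\xi)}\Upsilon(B\xi)+O(|\xi|^n).$$
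Choose a trigonometric polynomial $c$ with $c(\xi)=f(B\xi)/f(\xi)+O(|\xi|^n)$. This gives (3). ∎

The order $n$ is the highest possible in the sense of [13], namely the sum-rule order of $a$. Indeed, the number of vanishing moments never exceeds that order [13, §1.3]. Conversely, sum rules of order $k$ make the shifts of $\Phi$ reproduce all polynomials of degree less than $k$ [11]. Since $\Psi$ is orthogonal to those shifts, $k\le n$.
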